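\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\mathscr{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\dist}{dist}

\title[Aging for KPZ in higher dimensions]{Aging for the Kardar-Parisi-Zhang equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

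\begin{abstract}
We study the two-time correlations of the KPZ equation on $\re^d$ at fixed coupling, with a noise that is white in time and smooth in space. When the spatial covariance decays like $|x|^{-\alpha}$ and $\alpha$ is below a threshold depending only on $d$, we prove aging in every dimension, uniformly in the age. From the narrow wedge, the correlation between times $t$ and $at$ is of order $a^{-\chi}$, and its distance to one is of order $(a-1)^{2\chi}$ for $a$ near one, where $\chi=(2-\alpha)/(4+\alpha)$. For a general nonnegative kernel, we show that aging occurs on the linear time scale along a sequence of times, unless the fluctuations are subpolynomial. If the covariance decays more slowly than some power $|x|^{-\alpha}$ with $\alpha<2$, these times have positive logarithmic density. In dimensions one and two we prove the weak form of aging conjectured by Dembo and Deuschel, for the continuum equation with any such kernel. The key ingredient is a bound on time increments that does not depend on the age and takes the place of stationarity. We close the list of results with several open problems.
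\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A process $(h_t)$ ages if the time it needs to decorrelate grows with the time it has already run. The weakest version of this property asks that $\Corr(h_t,h_{t+s})$ have different limits according to the order in which $s$ and $t$ go to infinity. A much stronger version asks that the relevant lag be proportional to the age:
\[
\Corr(h_t,h_{at})\longrightarrow\rho(a)\in(0,1)\qquad\text{as }t\to\infty,\text{ for every }a>1 .
\]
The function $\rho$ is then called the aging function.

Dembo and Deuschel \cite{DD} showed that the solution of the parabolic Anderson model does not age. They conjectured that its logarithm does, in dimensions one and two, and at large coupling in higher dimensions. The conjecture led Deuschel, Moreno Flores and Orenshtein \cite{DMO} to compute the aging function of several stationary solvable models in $1+1$ dimensions. Their list of open problems includes non-stationary data and higher dimensions. In this paper we address both for the continuum model, whose logarithm solves the Kardar-Parisi-Zhang (KPZ) equation.

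\subsection{The KPZ equation with correlated noise}

Two-time correlations are well understood for solvable models on the line; see \cite{FS,FO,BG,DMO}. For the KPZ equation with space-time white noise and narrow wedge data, Corwin, Ghosal and Hammond \cite{CGH} proved that the correlation between times $t$ and $at$ is of order $a^{-1/3}$ for large $a$, and that its distance to one is of order $(a-1)^{2/3}$ for $a$ near one. All these works take exact formulas as an input. No such formulas are available for $d\ge2$, and we know of no earlier two-time estimate of this kind there.

The equation with a spatial covariance $R(x)\asymp|x|^{-\alpha}$ was analyzed by Medina, Hwa, Kardar and Zhang \cite{MHKZ}; see also \cite{JTF}. For $\alpha$ below a critical value, the predicted fluctuation and wandering exponents are
\begin{equation}\label{eq:flory}
\chi=\frac{2-\alpha}{4+\alpha},\qquad \xi=\frac{3}{4+\alpha}.
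\end{equation}
They solve $\chi=2\xi-1$ and $2\chi=1-\alpha\xi$. Note that $\chi$ exceeds the exponent $(2-\alpha)/4$ of the linear equation.

The associated polymer was introduced in \cite{RT}. Lacoin \cite{La} proved $\xi\ge3/(4+\alpha)$ and $2\chi\ge1-\alpha\xi$ for $\alpha<2\wedge d$, while the upper bound available there is M\'ejane's $\xi\le3/4$ \cite{Me}. Matching bounds are known for certain Poissonian potentials with large traps \cite{La2}. They are also known for fractional Brownian environments \cite{DEP}, which correspond to $\alpha<0$. For $\alpha>0$ the energy of a fixed path has variance of order $t\gg t^{2\chi}$, so one has to show that the polymer averages out the short wavelengths of the noise.

\subsection{Summary of results}

We prove three statements, in order of decreasing precision and increasing generality.

First, for $\alpha<\alpha_0(d)$ we obtain the bounds of \cite{CGH} in every dimension, with $1/3$ replaced by $\chi$ (Theorem \ref{thm:sharp}). Consequently the correlations have subsequential limits, and every such limit is an aging function. The proof requires the exact order of the variance, which we establish along the way.

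Second, for any kernel whose fluctuations are not subpolynomial, aging takes place on the linear time scale along a sequence of times (Theorem \ref{thm:general}). This applies to the whole range $\alpha<2$.

Third, the weak form of aging holds for every kernel and every coupling when $d\le2$ (Theorem \ref{thm:weak}).

We do not settle the conjecture of \cite{DD} in full. We do not treat the lattice model, and for a noise of finite range in $d\ge3$ our result is conditional on a lower bound for the variance.

\subsection{A warm up}

In \cite{DMO}, stationarity turns covariances into variances. Without stationarity we use the following inequalities. Let $\cF_s$ and $\cG_s$ be the $\sigma$-algebras generated by the noise before and after time $s$, and let $V(t)=\Var h_t$.

\begin{lemma}\label{lem:warm}
Let $s<t$. Suppose that $h_s$ is $\cF_s$-measurable and that $\varrho=\Corr(h_s,h_t)\ge0$. Then
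\[
\frac{\E\Var(h_t\mid\cF_s)}{2V(t)}\le1-\varrho\le\frac{\Var(h_t-h_s)}{V(t)},
\qquad
\varrho^2\le\frac{\E\Var(h_t\mid\cG_s)}{V(t)} .
\]
\end{lemma}

\begin{proof}
The number $(1-\varrho^2)V(t)=\min_c\Var(h_t-ch_s)$ lies between $\E\Var(h_t\mid\cF_s)$ and $\Var(h_t-h_s)$. Also $1-\varrho\le1-\varrho^2\le2(1-\varrho)$. For the last bound, $h_s$ is independent of $\cG_s$, so $\Cov(h_s,h_t)=\Cov(h_s,h_t-\E[h_t\mid\cG_s])$.
\end{proof}

We must therefore show that the noise in a time slab of length $\tau$, at either end of $[0,t]$, affects $h_t$ only at the scale of $h_\tau$, however large $t$ is. This amounts to a bound on the roughness of the profile that is uniform in time. We obtain it by a contraction from large scales to small ones.

All our estimates are driven by the growth rates of the small positive moments of the partition function. Our main tool for these is a convexity theorem of Chen \cite{Ch}, which goes back to \cite{AC}. It has recently been applied to polymers in \cite{LX,CNZ} and to spin glass fluctuations in \cite{AL}. We also borrow the coarse graining of fractional moments from \cite{CV,La} and the comparison of random and non-random fluctuations from \cite{AZ}. The idea of working at record scales appears in \cite{BSS}.

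\section{Aging in higher dimensions}

\subsection{The model}

Let $d\ge1$ and let $\wh$ be a white noise on $\re\times\re^d$. A \emph{kernel} is a smooth nonzero function $\varphi:\re^d\to[0,\infty)$ whose derivatives of all orders $k\ge0$ are square integrable. The coupling constant is included in $\varphi$. The noise $\varphi*\wh$ has spatial covariance $R(x)=\int\varphi(x+z)\varphi(z)\,dz$. We consider
\[
\partial_t\mathcal H=\tfrac12\Delta\mathcal H+\tfrac12|\nabla\mathcal H|^2+\varphi*\wh-\tfrac12R(0).
\]
For a path $\gamma$ on $[s,t]$ put $H(\gamma)=\int_s^t\int\varphi(\gamma_r-z)\wh(dr\,dz)$. Let $p_t$ be the heat kernel, and set
\[
Z(s,x;t,y)=p_{t-s}(y-x)\,E\big[e^{H(\gamma)-R(0)(t-s)/2}\big],
\]
where $\gamma$ is a Brownian bridge from $(s,x)$ to $(t,y)$. The Cole-Hopf solutions at the origin, from narrow wedge and flat data, are
\[
h_t=\log Z(0,0;t,0)\qquad\text{and}\qquad h_t=\log\int Z(0,x;t,0)\,dx .
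\]
Unless we say otherwise, $h_t$ denotes either one of them and $V(t)=\Var h_t$. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

\subsection{Slowly decaying correlations}

\begin{theorem}\label{thm:sharp}
For every $d\ge1$ there is $\alpha_0(d)\in(0,1/2)$ with the following property. Let $0<\alpha<\alpha_0(d)$, let $\varphi(x)\asymp(1+|x|)^{-(d+\alpha)/2}$, and define $\chi$ by \eqref{eq:flory}. There is $t_1$ such that, uniformly in $t\ge t_1$ and $a\ge1+2/t$,
\[
V(t)\asymp t^{2\chi},\qquad 1-\Corr(h_t,h_{at})\asymp\min(a-1,1)^{2\chi}.
\]
In the same range,
\begin{align*}
&\Corr(h_t,h_{at})\asymp a^{-\chi}&&\text{for the narrow wedge},\\
&c\,a^{\chi-1}\le\Corr(h_t,h_{at})\le C\,a^{-\chi}\sqrt{\log(2a)}&&\text{for flat data}.
\end{align*}
All constants depend only on $\varphi$.
\end{theorem}

Such kernels have $R(x)\asymp(1+|x|)^{-\alpha}$. The threshold $\alpha_0(d)$ does not depend on the strength of the noise.

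\begin{corollary}\label{cor:rho}
In the setting of Theorem \ref{thm:sharp}, every sequence of times tending to infinity has a subsequence along which $\Corr(h_t,h_{at})$ converges for all $a\ge1$. The limit $\rho$ is continuous, takes values in $(0,1)$ for $a>1$, and obeys the bounds of the theorem.
\end{corollary}

\subsection{General kernels}

\begin{theorem}\label{thm:general}
Let $d\ge1$, let $\varphi$ be any kernel, and let $\kappa>0$ satisfy $\limsup_{t\to\infty}t^{-2\kappa}V(t)=\infty$. There are an unbounded set $\cT\subset[1,\infty)$ and a constant $C=C(d,\kappa)$ such that, for all $t\in\cT$ and $1\le s\le t/2$,
\[
\Corr(h_{t-s},h_t)\ge1-C(s/t)^{2\kappa},\qquad
\Corr(h_s,h_t)\le C(s/t)^{\kappa}\sqrt{\log(t/s)} .
\]
If moreover $\liminf_{t\to\infty}t^{-2\chi_0}V(t)>0$ for some $\chi_0>\kappa$, then $\cT$ has positive lower logarithmic density. This last hypothesis holds in each of the following cases:
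\begin{enumerate}
\item $R(x)\ge c(1+|x|)^{-\alpha}$ with $0<\alpha<2$, and $\chi_0=(2-\alpha)/(4+\alpha)$;
\item $d=1$ and $\chi_0=1/5$.
\end{enumerate}
\end{theorem}

\begin{rk}
It is suggested in \cite{DMO} that aging in dimension two takes place on a logarithmic time scale. By Theorem \ref{thm:general}, the correlation at lags $t^b$ with $b<1$ can stay away from one for all large $t$ only if $V(t)=t^{o(1)}$.
\end{rk}

\subsection{Dimensions one and two}

\begin{theorem}\label{thm:weak}
Suppose that $d\le2$, or that $R(x)\ge c(1+|x|)^{-2}$. For all large $t$ and all $1\le s\le t/2$,
\[
1-\Corr(h_{t-s},h_t)\le\frac{Cs}{(\log t)^{2/3}},\qquad
\Corr(h_s,h_t)^2\le\frac{Cs}{(\log t)^{2/3}} .
\]
In particular $\Corr(h_t,h_{t+s})$ tends to $1$ as $t\to\infty$ for each fixed $s\ge1$, and to $0$ as $s\to\infty$ for each fixed $t\ge1$.
\end{theorem}

\section{Open problems}

\subsection{Noise of finite range}
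We expect linear aging at all large times throughout the strong disorder phase. For our method, the missing input is a doubling inequality $\Gamma(2\theta)\le C\,\Gamma(\theta)$ for the function $\Gamma$ of \eqref{eq:Gamma}.

\subsection{The aging function}
We do not know that the limit in Corollary \ref{cor:rho} is unique. For flat data we expect the lower bound $a^{\chi-1}$ to be the correct order. Our threshold $\alpha_0(d)$ is far from the predicted one, which is $1/2$ when $d=1$.

\subsection{The lattice model}
We use the invariance of the noise under shears at every step. A substitute is needed for the parabolic Anderson model on $\mathbb Z^d$.

\section{Proofs for the fractional moments}

\subsection{Some preliminaries}

By Jensen's inequality, $t\mapsto\E\log\int Z(0,0;t,y)\,dy$ is superadditive and lies in $[-R(0)t/2,0]$. Let $\lambda\in[-R(0)/2,0]$ be its growth rate. Define
\[
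L(s,x;t,y)=\log\frac{Z(s,x;t,y)}{p_{t-s}(y-x)}-\lambda(t-s),\qquad
F_t(x)=\log\int p_t(y-x)e^{L(0,x;t,y)}dy,
\]
and write $L_t=L(0,0;t,0)$, $F_t=F_t(0)$ and $A(t)=-\E L_t$. We use the Chapman-Kolmogorov equation and the independence of disjoint time slabs without comment. We also need the following two standard facts.

\smallskip
\emph{Symmetries.} The law of $\wh$ is invariant under time shifts, time reversal, and the shears $(r,z)\mapsto(r,z+f(r))$ with $f$ continuous. Taking $f$ affine, we see that $(x,y)\mapsto L(s,x;t,y)$ is a stationary field on $\re^{2d}$. Up to deterministic constants, $h_t$ has the law of $L_t$ for the narrow wedge and of $F_t$ for flat data.

Let $X$ be one of $h_t$, $L_t$, $F_t$, and let $\langle\cdot\rangle$ be the corresponding polymer measure. Let $\zeta$ be a linear combination of coordinates of the path, with variance $v$ under the reference Gaussian measure. The Cameron-Martin formula turns the weight $e^\zeta$ into a deterministic shift of the path, which a shear absorbs. Therefore
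\begin{equation}\label{eq:shear}
\log\langle e^{\zeta}\rangle=\tfrac v2+X'-X,\qquad\text{where $X'$ has the law of $X$.}
\end{equation}

\smallskip
\emph{Derivatives.} Let $X=\log\int e^{H(\gamma)}m(d\gamma)$ for a finite measure $m$ on paths of duration $t$. Then $X$ is a convex function of the noise. Its Malliavin derivative is $D_{r,z}X=\langle\varphi(\gamma_r-z)\rangle$, which has squared norm at most $R(0)t$. Set
\[
\psi_X(\theta)=\theta^{-1}\log\E e^{\theta X},\qquad\psi_X(0)=\E X .
\]

\begin{lemma}\label{lem:chen}
For such $X$, the function $\psi_X$ is convex on $[0,\infty)$, and
\begin{equation}\label{eq:var}
\Var X\le2\theta^{-1}\big(\psi_X(\theta)-\psi_X(0)\big)\qquad(\theta>0).
\end{equation}
\end{lemma}

\begin{proof}
Theorem 1 of \cite{Ch} states that $\psi_X$ is convex when $X$ is a convex function of a finite-dimensional standard Gaussian vector with all exponential moments finite. Apply it to the conditional expectation of $X$ given the first $n$ coordinates of $\wh$ in an orthonormal basis. Then let $n\to\infty$, using Gaussian concentration for uniform integrability. Finally, $\psi_X'(0)=\frac12\Var X$.
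\end{proof}

For $\theta\in(0,1]$ let $\Lambda_t(\theta)=\log\E e^{\theta L_t}$ and $\Phi_t(\theta)=\log\E e^{\theta F_t}$. The concavity of $x^\theta$ shows that $\Lambda_t\le\Phi_t$ and that $\Phi_t(\theta)$ is superadditive in $t$. Put
\begin{equation}\label{eq:Gamma}
\Gamma(\theta)=\lim_{t\to\infty}\frac{\Phi_t(\theta)}t=\sup_{t>0}\frac{\Phi_t(\theta)}t,\qquad g(\theta)=\frac{\Gamma(\theta)}{\theta^2}.
\end{equation}
Together with Jensen's inequality, this gives
\begin{equation}\label{eq:basic}
-R(0)t/2\le-A(t)\le\E F_t\le0,\qquad\Lambda_t(\theta)\le\Phi_t(\theta)\le t\Gamma(\theta).
\end{equation}
By Lemma \ref{lem:chen}, $\Gamma(\theta)/\theta$ is convex on $[0,1]$ if we give it the value $\lim\E F_t/t=0$ at the origin. Hence $g$ is nondecreasing, it is continuous on $(0,1)$, and $0\le g\le g(1)=-\lambda\le R(0)/2$.

\subsection{Coarse graining}

\begin{lemma}\label{lem:cube}
Let $0<s\le t$, $\theta\in(0,1]$ and $w=\sqrt{s/\theta}$. Let $Q,Q'$ be cubes of side $w$ and let $m$ be a probability measure on $Q\times Q'$. Then, with $C=C(d)$,
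\[
\E\Big(\int e^{L(0,x;t,y)}dm\Big)^\theta\le\exp\big(\Lambda_{t+2s}(\theta)+2\theta A(s)+C\big).
\]
\end{lemma}

\begin{proof}
The left side does not change when $m$ is translated in $\re^{2d}$, and it is concave in $m$. We may thus assume $Q=Q'=[0,w]^d$ and replace $m$ by its convolution $\tilde m$ with the uniform law on $[0,w]^{2d}$. The density of $\tilde m$ is at most $w^{-2d}\le s^{-d}$ and vanishes outside $[0,2w]^{2d}$. On that set,
\[
\nu(x,y):=\frac{p_s(x)p_t(y-x)p_s(y)}{p_{t+2s}(0)}\ge(2\pi s)^{-d}e^{-6d/\theta}.
\]
Let $X=\int e^{L(0,x;t,y)}d\tilde m$ and $d\pi=X^{-1}e^{L(0,x;t,y)}d\tilde m$. Then
\[
e^{L(-s,0;t+s,0)}\ge e^{-C/\theta}X\int e^{L(-s,0;0,x)+L(t,y;t+s,0)}d\pi .
\]
Raise this to the power $\theta$ and condition on the noise in $[0,t]$, which determines $X$ and $\pi$. Jensen's inequality gives $e^{\Lambda_{t+2s}(\theta)}\ge e^{-C-2\theta A(s)}\,\E X^\theta$.
\end{proof}

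\begin{lemma}\label{lem:junction}
Let $T\ge3s>0$. With $C=C(d)$, we have for $\theta\in(0,1]$
\begin{equation}\label{eq:J}
\Lambda_T(\theta)\ge(T-2s)\Gamma(\theta)-2\theta A(s)-\tfrac d2\log(T/s)-C,
\end{equation}
and for $\theta\in(0,1/2]$
\begin{equation}\label{eq:A}
A(T)\le2T\theta\big(g(2\theta)-g(\theta)\big)+4s\theta g(\theta)+4A(s)+\frac{d\log(T/s)+C}{\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t=T-2s$ and tile $\re^d$ by cubes of side $w=\sqrt{s/\theta}$. For a finite measure $\mu$ write $\|\mu\|=\sum_Q\mu(Q)^\theta$, and let
\[
\mu'(dy)=\int\mu(dx)\,p_t(y-x)e^{L(0,x;t,y)}dy .
\]
The measure $\mu(dx)p_t(y-x)dy$ gives $Q\times Q'$ a mass of at most $C\mu(Q)e^{-\dist(Q,Q')^2/4t}$. Moreover $\sum_{Q'}e^{-\theta\dist(Q,Q')^2/4t}\le C(t/s)^{d/2}$. By the subadditivity of $x^\theta$ and Lemma \ref{lem:cube},
\[
\E\|\mu'\|\le C(t/s)^{d/2}e^{\Lambda_T(\theta)+2\theta A(s)}\|\mu\| .
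\]
Iterating $n$ times from $\mu=\delta_0$ bounds $e^{\Phi_{nt}(\theta)}$. Letting $n\to\infty$ gives \eqref{eq:J}.

By Lemma \ref{lem:chen}, $\psi_{L_T}(\theta)\le\frac12\psi_{L_T}(0)+\frac12\psi_{L_T}(2\theta)$. With \eqref{eq:basic}, this implies
\[
\Lambda_T(\theta)\le-\tfrac12\theta A(T)+T\theta^2g(2\theta).
\]
Combining with \eqref{eq:J} yields \eqref{eq:A}.
\end{proof}

\subsection{Consequences of a power law bound}

Let $\eta\ge0$, $M\ge M_0:=\max(R(0),2)$ and $\theta_*\in(0,1]$. We shall often assume that
\begin{equation}\label{eq:E}
g(\theta)\le M\theta^\eta\qquad\text{for all }\theta\in[\theta_*,1].\tag{E}
\end{equation}
In that case we set
\[
\sigma(t)=(Mt)^{1/(2+\eta)},\qquad t_*=\big(M\theta_*^{2+\eta}\big)^{-1},
\]
so that $\sigma(t_*)=1/\theta_*$ and $\sigma(1/2)\ge1$. The assumption gives $t\,\Gamma(1/\sigma(t))\le1$ for $1/2\le t\le t_*$. It always holds with $\eta=0$ and $M=M_0$, for every $\theta_*$.

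In this subsection and in Section \ref{sec:two}, constants depend only on $d$ and on an upper bound for $\eta$. In particular they do not depend on $M$, $\theta_*$ or $\varphi$.

\begin{lemma}\label{lem:mean}
Under \eqref{eq:E}, $A(t)\le C\sigma(t)$ for all $t\le t_*$.
\end{lemma}

\begin{proof}
If $\sigma(t)<2$, then $A(t)\le Mt/2\le2^\eta\sigma(t)$ by \eqref{eq:basic}. Otherwise apply \eqref{eq:A} with $T=t$, $\theta=1/\sigma(t)$ and $s=8^{-2-\eta}t$. We get $A(t)\le4A(s)+C\sigma(t)$. Since $\sigma(s)=\sigma(t)/8$, the claim follows by induction.
\end{proof}

The next lemma says that the noise changes the solution of the heat equation by $O(\sigma(t))$ on the logarithmic scale, up to a term that measures how far the endpoints are spread.

\begin{lemma}\label{lem:H}
Assume \eqref{eq:E}, and let $1/2\le t\le t_*$ and $\eps\in(0,1]$. For a probability measure $m$ on $\re^{2d}$ put
\[
X=\log\int e^{L(0,x;t,y)}dm,\qquad\Delta=\log\int e^{\eps(|x|^2+|y|^2)/t}dm .
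\]
Then
\[
\|X\|_2\le C\big(\Delta+\sigma(t)\log(e/\eps)\big),\qquad\Var X\le C\sigma(t)\big(\Delta+\sigma(t)\log(e/\eps)\big).
\]
If $m$ is a centered Gaussian measure with covariance at most $\tau$ times the identity, then $\|X\|_2\le C(\sigma(t)+\sigma(\tau))$. In particular $V(t)\le C\sigma(t)^2$.
\end{lemma}

\begin{proof}
Take $\theta=1/\sigma(t)$ and tile $\re^d$ by cubes of side $w=\sqrt{t/\theta}$. We have $\Lambda_{3t}(\theta)\le3$, and $\theta A(t)\le C$ by Lemma \ref{lem:mean}. Lemma \ref{lem:cube} with $s=t$ and Markov's inequality then give
\[
\E e^{\theta X}\le C\sum_{Q,Q'}m(Q\times Q')^\theta
\le Ce^{\theta\Delta}\Big(\sum_Qe^{-\eps\dist(0,Q)^2/w^2}\Big)^2\le C\eps^{-d}e^{\theta\Delta}.
\]
Therefore
\[
-C\sigma(t)\le-A(t)\le\E X\le\psi_X(\theta)\le\Delta+C\sigma(t)\log(e/\eps).
\]
The first two claims now follow from \eqref{eq:var}. In the Gaussian case take $\eps=\min(1,t/4\tau)$. Then $\Delta\le d\log2$ and $\sigma(t)\log(e/\eps)\le C(\sigma(t)+\sigma(\tau))$.
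\end{proof}

\section{Proofs of the two-time estimates}\label{sec:two}

\subsection{Roughness of the profile}

Define the stationary profile $u_t$ by
\[
u_t(y)=L(0,0;t,y)\qquad\text{or}\qquad u_t(y)=\log\int p_t(y-x)e^{L(0,x;t,y)}dx,
\]
for narrow wedge and flat data respectively. Then $h_t-u_t(0)$ is deterministic. For $0<T\le t/2$,
\begin{equation}\label{eq:flow}
e^{u_t(y)}=\int p_{\omega T}(z-\omega y)\,e^{u_{t-T}(z)+L(t-T,z;t,y)}dz,
\end{equation}
where $\omega=(t-T)/t$ for the narrow wedge and $\omega=1$ for flat data. In both cases $\omega\in[1/2,1]$.

We measure the roughness of $u_t$ by
\[
k_t(b)=\log\int p_b(z)e^{u_t(z)-u_t(0)}dz,\qquad b>0 .
\]
Let $m_{t,b}$ be the probability measure with density proportional to $p_be^{u_t}$. Since $p_b(z)e^{|z|^2/4b}=2^{d/2}p_{2b}(z)$, we have
\begin{equation}\label{eq:G}
G_t(b):=\log\int e^{|z|^2/4b}\,dm_{t,b}=k_t(2b)-k_t(b)+\tfrac d2\log2 .
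\end{equation}

\begin{proposition}\label{prop:rough}
Under \eqref{eq:E}, $\|k_t(\tau)\|_2\le C\sigma(\tau)$ for all $1/2\le t\le t_*$ and $\tau\ge1/2$.
\end{proposition}

\begin{proof}
The variable $k_t(\tau)$ is the difference of two variables covered by the Gaussian case of Lemma \ref{lem:H}, with covariances at most $2(t+\tau)$. Hence
\begin{equation}\label{eq:crude}
\|k_t(\tau)\|_2\le C\big(\sigma(t)+\sigma(\tau)\big).
\end{equation}
In particular, the supremum $\Xi$ of $\|k_t(\tau)\|_2/\sigma(\tau)$ over the stated range is finite.

Let $n\ge4$ be chosen later. We write $C_n$ for constants that depend on $n$, while $C$ does not. If $n\tau>t/2$, then \eqref{eq:crude} gives $\|k_t(\tau)\|_2\le C_n\sigma(\tau)$.

Assume now that $T:=n\tau\le t/2$. Put $T_0=\omega T$ and $T_1=\omega T+\omega^2\tau$, which both lie in $[T/2,2T]$, and put $t'=t-T$. By \eqref{eq:flow},
\begin{equation}\label{eq:split}
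k_t(\tau)=k_{t'}(T_1)-k_{t'}(T_0)+X_1-X_0,\qquad X_i=\log\int e^{L(t',z;t,y)}\,\bar m_i(dz,dy).
\end{equation}
Here $\bar m_0=m_{t',T_0}\otimes\delta_0$, and $\bar m_1$ is the probability measure with density proportional to $p_\tau(y)p_{T_0}(z-\omega y)e^{u_{t'}(z)}$. Both measures are $\cF_{t'}$-measurable.

We first bound the difference $k_{t'}(T_1)-k_{t'}(T_0)$. As $0\le T_1-T_0\le2T_0/n$, we have
\[
c\le p_{T_1}(z)/p_{T_0}(z)\le e^{|z|^2/(nT_0)} .
\]
Jensen's inequality then gives
\begin{equation}\label{eq:first}
-C\le k_{t'}(T_1)-k_{t'}(T_0)\le\tfrac4n\,G_{t'}(T_0).
\end{equation}

Next we bound $X_0$ and $X_1$. Under $\bar m_1$, the law of $z$ is $m_{t',T_1}$. Given $z$, the point $y$ is Gaussian with covariance at most $\tau$ and mean $c'z$, where $c'=\omega\tau/T_1\in[0,1]$. Using $|z|^2+|y|^2\le3|z|^2+2|y-c'z|^2$ and $T_i\le2T$, we get
\[
\log\int e^{(|z|^2+|y|^2)/24T}d\bar m_i\le G_{t'}(T_i)+C,\qquad i=0,1 .
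\]
Apply Lemma \ref{lem:H} conditionally on $\cF_{t'}$, with $\eps=1/(24n)$. By Jensen's inequality, the corresponding $\Delta$ is at most $(G_{t'}(T_i)+C)/n$. Thus
\begin{equation}\label{eq:second}
\|X_i\|_2\le\tfrac Cn\|G_{t'}(T_i)\|_2+C_n\sigma(\tau).
\end{equation}

Finally, \eqref{eq:G} shows that $\|G_{t'}(T_i)\|_2\le2\Xi\,\sigma(4n\tau)+C$, and $\sigma(4n\tau)\le2\sqrt n\,\sigma(\tau)$. Inserting \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:split}, we obtain
\[
\Xi\le Cn^{-1/2}\,\Xi+C_n .
\]
It remains to choose $n$ so that $Cn^{-1/2}\le1/2$.
\end{proof}

\subsection{The effect of a time slab}

From now on $\langle\cdot\rangle_t$ is the polymer measure associated with $h_t$. Its paths satisfy $\gamma_t=0$. For the narrow wedge they also satisfy $\gamma_0=0$.

\begin{proposition}\label{prop:slab}
Assume \eqref{eq:E}, and let $t\le t_*$ and $1\le\tau\le t/2$. Then
\begin{enumerate}
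\item[(a)] $\Var(h_t-h_{t-\tau})\le C\sigma(\tau)^2$;
\item[(b)] $\E\langle|\gamma_{t-\tau}|^2\rangle_t\le C\tau\sigma(\tau)$, and for the narrow wedge the same bound holds for $\gamma_\tau$;
\item[(c)] $\E\Var(h_t\mid\cG_\tau)$ is at most $C\sigma(\tau)^2$ for the narrow wedge, and at most $C\sigma(\tau)^2\log(t/\tau)$ for flat data.
\end{enumerate}
\end{proposition}

\begin{proof}
Use \eqref{eq:flow} with $T=\tau$, and put $t'=t-\tau$ and $b=\omega\tau\ge1/2$. For $b'\in\{b,2b\}$ let
\[
X(b')=\log\int e^{L(t',z;t,0)}\,m_{t',b'}(dz).
\]
Apply Lemma \ref{lem:H} conditionally on $\cF_{t'}$, with $\eps=1/8$. Then $\Delta\le G_{t'}(b')$, whose $L^2$ norm is at most $C\sigma(\tau)$ by Proposition \ref{prop:rough}. Hence
\[
\|X(b')\|_2\le C\sigma(\tau),\qquad\E\Var\big(X(b)\mid\cF_{t'}\big)\le C\sigma(\tau)^2 .
\]
We also have the two identities
\begin{align*}
u_t(0)-u_{t'}(0)&=k_{t'}(b)+X(b),\\
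\log\big\langle e^{|\gamma_{t'}|^2/4b}\big\rangle_t&=G_{t'}(b)+X(2b)-X(b).
\end{align*}
The first gives (a), as well as $\E\Var(h_t\mid\cF_{t'})\le C\sigma(\tau)^2$. The second gives the first part of (b), by Jensen's inequality. For the narrow wedge, time reversal yields the rest of (b) and also (c).

For flat data, $h_t$ differs by a $\cG_\tau$-measurable variable from $\log\int e^{L(0,x;\tau,y)}dm$, where $m$ is the following $\cG_\tau$-measurable law. The point $y$ has law $\mu(dy)\propto p_{t'}(y)e^{L(\tau,y;t,0)}dy$, and $x-y$ is independent of $y$ with density $p_\tau$. Apply Lemma \ref{lem:H} conditionally on $\cG_\tau$, with $\eps=\tau^2/12t^2$. By Jensen's inequality,
\[
\Delta\le C+\log\int e^{3\eps|y|^2/\tau}d\mu\le C+\frac\tau t\log\int e^{|y|^2/4t'}d\mu .
\]
As in \eqref{eq:G}, the last logarithm is a constant plus the difference of two variables covered by the Gaussian case of Lemma \ref{lem:H}. Its mean is therefore at most $C\sigma(t)$. Since $\tau\sigma(t)/t\le\sigma(\tau)$, we get $\E\Delta\le C\sigma(\tau)$, and (c) follows.
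\end{proof}

\section{Proofs of the lower bounds}

Let $\Pi^t_r=\E[\langle\gamma_r\in\cdot\rangle_t\mid\cF_r]$. The Clark-Ocone formula \cite{Nu} gives, for $s\le t$,
\begin{align}
\Cov(h_s,h_t)&=\int_0^s\E\iint R(x-y)\,\Pi_r^s(dx)\Pi^t_r(dy)\,dr,\label{eq:cov}\\
\E\Var(h_t\mid\cF_s)&=\int_s^t\E\iint R(x-y)\,\Pi_r^t(dx)\Pi^t_r(dy)\,dr.\label{eq:condvar}
\end{align}
In particular all correlations are nonnegative, so Lemma \ref{lem:warm} applies. If $R(x)\ge c(1+|x|)^{-\alpha}$, then Jensen's inequality gives
\begin{equation}\label{eq:overlap}
\E\iint R(x-y)\,\Pi_r^s(dx)\Pi^t_r(dy)\ge c\big(1+\E\langle|\gamma_r|^2\rangle_s+\E\langle|\gamma_r|^2\rangle_t\big)^{-\alpha/2}.
\end{equation}

The next proposition is a version of the arguments of \cite{La,Me}, in the form we need.

\begin{proposition}\label{prop:lower}
For every kernel and all $0<r\le t$,
\begin{equation}\label{eq:disp}
\E\langle|\gamma_{t-r}|^2\rangle_t\le Cr\sqrt{1+V(t)} .
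\end{equation}
Let $\alpha\in(0,2]$, and suppose that $\alpha=d$ or that $R(x)\ge c(1+|x|)^{-\alpha}$. Then for all large $t$,
\[
V(t)\ge c\,t^{2(2-\alpha)/(4+\alpha)}\quad\text{if }\alpha<2,\qquad V(t)\ge c\,(\log t)^{2/3}\quad\text{if }\alpha=2 .
\]
\end{proposition}

\begin{proof}
Let $\zeta$ be one coordinate of $\gamma_{t-r}$ and let $q>0$. Applying \eqref{eq:shear} to $\pm q\zeta$ gives $\langle e^{q|\zeta|}\rangle_t\le2e^D$ for a variable $D\ge0$ with $\E D^2\le C(q^4r^2+V(t))$. The function $\log^2$ is concave on $[e,\infty)$, so $q^2\langle\zeta^2\rangle_t\le\log^2(e+2e^D)$. Hence
\[
\E\langle\zeta^2\rangle_t\le C\big(q^2r^2+(1+V(t))/q^2\big).
\]
The choice $q^2=\sqrt{1+V(t)}/r$ proves \eqref{eq:disp}.

If $\alpha=d$, then \eqref{eq:overlap} with $s=t$ holds for every kernel. Indeed, the double integral is a convex function of $\Pi_r^t$, so we may replace $\Pi_r^t$ by its mean $\pi$. The covariance $R$ is nonnegative and bounded below near the origin. The integral is therefore at least $c\sum_Q\pi(Q)^2$, where the cubes $Q$ have a small fixed side. Half of the mass of $\pi$ lies in $C(1+\E\langle|\gamma_r|^2\rangle_t)^{d/2}$ such cubes, and Cauchy-Schwarz gives the claim.

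In both cases \eqref{eq:cov}, \eqref{eq:overlap} and \eqref{eq:disp} yield
\[
V(t)\ge c\,(1+V(t))^{-\alpha/4}\int_0^t(1+r)^{-\alpha/2}dr,
\]
which implies the stated bounds.
\end{proof}

\section{Proofs for slowly decaying correlations}

We now verify \eqref{eq:E} with the optimal exponent. If it failed, there would be a scale at which $g$ varies slowly. Convexity would force $F_T$ to be almost Gaussian there, with a mean much smaller than its standard deviation. The polymer could then gain more than this mean by choosing between two almost independent regions, which is impossible. The first lemma bounds the possible gain.

\begin{lemma}\label{lem:choice}
For all $S,T>0$ and $v\in\re^d$,
\[
\E|F_T(0)-F_T(v)|\le2A(S)+2A(T)+3+2|v|^2/S .
\]
\end{lemma}

\begin{proof}
Let $J(x)=L(-S,0;0,x)+F_T(x)$. The variable $I=\log\int p_S(x)e^{J(x)}dx$ has the law of $F_{S+T}$, so $\E I\le0$. Let $x^+$ be the point of $\{x,x+v\}$ at which $F_T$ is larger. It depends only on the noise after time $0$. We have
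\[
2e^I=\int\big(p_S(x)e^{J(x)}+p_S(x+v)e^{J(x+v)}\big)dx\ge\int p_S(x)\,\frac{p_S(x^+)}{p_S(x)}\,e^{J(x^+)}dx .
\]
The logarithm of the ratio is at least $-|x\cdot v|/S-|v|^2/2S$. Its integral against $p_S$ is therefore at least $-\frac12-|v|^2/S$. By Jensen's inequality and stationarity,
\[
0\ge\E I\ge-\log2-\tfrac12-|v|^2/S-A(S)+\E\max\big(F_T(0),F_T(v)\big).
\]
We conclude from $|a-b|=2\max(a,b)-a-b$ and $\E F_T\ge-A(T)$.
\end{proof}

\begin{proposition}\label{prop:moment}
There is $\eta_0(d)\in(0,1)$ with the following property. Suppose that $\int_{|z|>b}\varphi^2\le C_\varphi b^{-\alpha}$ for all $b>0$, where $0<\alpha<1/2$ and $\eta:=3\alpha/(2-\alpha)\le\eta_0(d)$. Then there is $M\ge M_0$ such that $g(\theta)\le M\theta^\eta$ for all $\theta\in(0,1]$.
\end{proposition}

\begin{proof}
Let $\delta=10^{-7}$, and choose $M\ge M_0$ so large that $C_\varphi M^{\alpha/2-1}\le\delta^3/8$. Suppose that the conclusion fails. For $\theta\ge1/2$ we have $g(\theta)\le R(0)/2<M\theta^\eta$. By continuity there is a largest $\theta_*\le1/2$ with $g(\theta_*)=M\theta_*^\eta$. Then \eqref{eq:E} holds. Writing $\sigma_*=1/\theta_*$ and $g_*=g(\theta_*)$, we have
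\[
t_*g_*=\sigma_*^2,\qquad g(2\theta_*)\le2^\eta g_*\le(1+\eta)g_* .
\]
Set
\[
K=1/\eta,\qquad B=K^{1/4},\qquad S=Kt_*,\qquad T=Bt_* .
\]
In this proof $C$ depends only on $d$, and $K$ is large in terms of $d$.

\smallskip
\emph{Step 1: the mean is small.} Lemma \ref{lem:mean} gives $A(t_*)\le C\sigma_*$. By \eqref{eq:A} with $s=t_*$ and $\theta=\theta_*$,
\begin{equation}\label{eq:smallmean}
A(S)+A(T)\le C\sigma_*\log K .
\end{equation}

\smallskip
\emph{Step 2: the fluctuations are large.} Let $\psi=\psi_{F_T}$. By \eqref{eq:basic} and \eqref{eq:J},
\[
\psi(\theta_*)\ge\sigma_*(B-C\log K),\qquad\psi(2\theta_*)\le\sigma_*(2B+2).
\]
For $u\in[0,1]$, convexity gives $\psi(u\theta_*)\ge(2-u)\psi(\theta_*)-(1-u)\psi(2\theta_*)$. On the other hand, \eqref{eq:basic} and the monotonicity of $g$ give $\psi(u\theta_*)\le Tu\theta_*g_*$. Thus
\[
\sigma_*(uB-C\log K)\le\psi(u\theta_*)\le\sigma_*uB .
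\]
Let $N=F_T/(\sigma_*\sqrt B)$. For large $K$ it follows that $x-\frac12\le\psi_N(x)\le x$ on $[0,2]$. Hence $\E N\le0$, $\E e^N\ge e^{1/2}$ and $\E e^{2N}\le e^4$, and \eqref{eq:var} gives $\Var N\le3$. The Paley-Zygmund inequality for $e^N$ and Cantelli's inequality for $N$ now yield
\begin{equation}\label{eq:spread}
\p(N\ge1/4)\ge1/500,\qquad\p(N\le1/8)\ge1/500 .
\end{equation}

\smallskip
\emph{Step 3: the polymer stays in a tube.} Let $\langle\cdot\rangle$ be the polymer measure of $F_T$, whose paths start at the origin. Let $D_j$ be the largest modulus of a coordinate of an increment of $\gamma$ over one of the $2^j$ dyadic subintervals of $[0,T]$. For $q>0$, bound $e^{qD_j}$ by a sum of $2d\,2^j$ exponentials and apply \eqref{eq:shear} to each of them. This gives
\[
q\langle D_j\rangle\le\tfrac12q^22^{-j}T+\sigma_*\log\sum_{i=1}^{2d\,2^j}e^{\theta_*F^{(i)}}-F_T,
\]
where each $F^{(i)}$ has the law of $F_T$. Since $\Phi_T(\theta_*)\le B$, we get from \eqref{eq:smallmean}
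\[
q\,\E\langle D_j\rangle\le\tfrac12q^22^{-j}T+C(j+1)B\sigma_* .
\]
Optimizing in $q$ and summing over $j\ge0$, we obtain
\[
\E\big\langle\sup_{r\le T}|\gamma_r|\big\rangle\le CB\sqrt{t_*\sigma_*}.
\]
Let $b=C_1B\sqrt{t_*\sigma_*}$, and let $F^b$ be defined as $F_T$ but with the paths restricted to $\sup|\gamma_r|\le b$. If $C_1=C_1(d)\ge1$ is large enough, Markov's inequality shows that $0\le F_T-F^b\le\log2$ with probability at least $1-\delta/2$.

\smallskip
\emph{Step 4: the distant noise is negligible.} Let $Y$ be the conditional expectation of $F^b/(\sigma_*\sqrt B)$ given $\wh$ on $[0,T]\times\{|z|<2b\}$. The Gaussian Poincar\'e inequality in the remaining noise gives
\[
\E\Big(\frac{F^b}{\sigma_*\sqrt B}-Y\Big)^2\le\frac T{\sigma_*^2B}\int_{|z|>b}\varphi^2
\le\frac{C_\varphi\,(t_*\sigma_*)^{-\alpha/2}}{g_*}=C_\varphi M^{\alpha/2-1}\le\frac{\delta^3}8 .
\]
The equality uses $(t_*\sigma_*)^{-1}=M\theta_*^{3+\eta}$ and $(3+\eta)\alpha/2=\eta$. Together with Step 3 and Chebyshev's inequality, this shows that $\p(|N-Y|>\delta)\le\delta$ for large $K$.

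\smallskip
\emph{Step 5: the contradiction.} Take $|v|=4b$, and let $(N',Y')$ be the pair $(N,Y)$ built from the starting point $v$. The variables $Y$ and $Y'$ are independent. By \eqref{eq:spread} and Step 4,
\[
\p\big(N-N'\ge\tfrac18-4\delta\big)\ge\big(\tfrac1{500}-\delta\big)^2-2\delta\ge3\cdot10^{-6},
\]
so $\E|N-N'|\ge\delta$. However, $|v|^2/S=16C_1^2B^2\sigma_*/K\le C\sigma_*$. Lemma \ref{lem:choice} and \eqref{eq:smallmean} therefore give
\[
\E|N-N'|\le C\,K^{-1/8}\log K .
\]
This is less than $\delta$ once $K=1/\eta$ exceeds a constant depending only on $d$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Define $\alpha_0$ by $3\alpha_0/(2-\alpha_0)=\eta_0(d)$. The hypothesis on $\varphi$ gives the tail bound of Proposition \ref{prop:moment}, and also $R(x)\ge c(1+|x|)^{-\alpha}$. So \eqref{eq:E} holds for every $\theta_*$, with a fixed $M$ and $1/(2+\eta)=\chi$. Lemma \ref{lem:H} and Proposition \ref{prop:lower} give $V(t)\asymp t^{2\chi}$ for $t\ge t_1$, where we may take $t_1\ge4$. Recall that $1+\chi=2\xi$ and $1-\alpha\xi=2\chi$.

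\emph{The distance to one.} For $a\le2$, the upper bound on $1-\Corr(h_t,h_{at})$ follows from Lemma \ref{lem:warm} and Proposition \ref{prop:slab}(a). For $a\ge2$ it is trivial. For the lower bound, let $\tau=\min((a-1)t,at/2)\ge2$. In \eqref{eq:condvar}, keep only the times $r$ with $at-r\in[\tau/2,\tau]$. By \eqref{eq:overlap} and Proposition \ref{prop:slab}(b),
\[
\E\Var(h_{at}\mid\cF_t)\ge c\,\tau^{1-\alpha\xi}=c\,\tau^{2\chi}.
\]
As $\tau/(at)\ge\frac12\min(a-1,1)$, Lemma \ref{lem:warm} gives the claim.

\emph{The correlation.} For $a\ge2$, the upper bounds follow from Lemma \ref{lem:warm} and Proposition \ref{prop:slab}(c). For $a\le2$ they are trivial.

For the narrow wedge, Proposition \ref{prop:slab}(b) shows that both $\E\langle|\gamma_r|^2\rangle_t$ and $\E\langle|\gamma_r|^2\rangle_{at}$ are at most $Ct^{2\xi}$ when $r\in[t/4,t/2]$. By \eqref{eq:cov} and \eqref{eq:overlap}, $\Cov(h_t,h_{at})\ge c\,t^{2\chi}$. Hence the correlation is at least $c\,a^{-\chi}$.

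For flat data, \eqref{eq:disp} bounds both second moments by $C(at)^{2\xi}$. Then $\Cov(h_t,h_{at})\ge c\,t(at)^{-\alpha\xi}$, and the correlation is at least $c\,a^{-\alpha\xi-\chi}=c\,a^{\chi-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rho}]
Let $\hat h_t$ be $h_t$ normalized to have mean zero and variance one. By Theorem \ref{thm:sharp}, for $1\le a\le a'$,
\[
\|\hat h_{at}-\hat h_{a't}\|_2\le C(a'-a+1/t)^\chi .
\]
When $(a'-a)t<2$, this follows by comparing both variables with $\hat h_{a't+2}$. The functions $a\mapsto\E[\hat h_t\hat h_{at}]$ are thus asymptotically equicontinuous, and a diagonal argument concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Since $V(t)\le R(0)t$, we have $\kappa<1/2$. Let $\eta=1/\kappa-2$ and
\[
M(\theta)=\max\Big(M_0,\sup_{\theta\le\theta'\le1}g(\theta')/\theta'^{\,\eta}\Big),\qquad t(\theta)=\big(M(\theta)\theta^{2+\eta}\big)^{-1}.
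\]
For every $\theta$, \eqref{eq:E} holds with $\theta_*=\theta$, $M=M(\theta)$ and $t_*=t(\theta)$. Call $\theta\le1/2$ a \emph{record} if $g(\theta)=M(\theta)\theta^\eta$. On $(0,1/2)$, the function $M$ is locally constant away from the records. If $M$ were bounded, Lemma \ref{lem:H} would give $V(t)=O(t^{2\kappa})$. So there are arbitrarily small records.

\emph{Aging at a record.} Let $\theta$ be a record, so that $t(\theta)\Gamma(\theta)=1$. Let $t=Kt(\theta)$ for a constant $K\ge3$, and put $N=\theta u_t(0)$. By \eqref{eq:J} with $s=t(\theta)$ and Lemma \ref{lem:mean},
\[
\log\E e^N\ge\Lambda_t(\theta)\ge K-\tfrac d2\log K-C\ge1
\]
if $K=K(d,\kappa)$ is large. By \eqref{eq:basic}, $\E N\le0$ and $\log\E e^{2N}\le2^{2+\eta}K$. The Paley-Zygmund inequality gives $\p(N\ge1/2)\ge c$, and so $V(t)\ge c/\theta^2$.

Since $g$ is monotone, \eqref{eq:E} also holds with $\theta_*=\theta/\sqrt K$ and $M=K^{\eta/2}M(\theta)$. For these parameters $t_*=t$, $\sigma(t)=\sqrt K/\theta$ and $\sigma(s)=(s/t)^\kappa\sigma(t)$. The two bounds of the theorem now follow from Lemma \ref{lem:warm} and Proposition \ref{prop:slab}(a),(c). We take
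\[
\cT=\{Kt(\theta):\theta\text{ is a record}\}\cap[1,\infty).
\]
This set is unbounded, because $t(\theta)=1/\Gamma(\theta)\ge2/(R(0)\theta^2)$ at a record.

\emph{Density.} Let $\beta(x)=\log M(e^{-x})$. This function is nondecreasing, and it is $\eta$-Lipschitz because $g$ is monotone. Hence $U(x)=\log t(e^{-x})=(2+\eta)x-\beta(x)$ satisfies $2\le U'\le2+\eta$ almost everywhere.

Suppose that $V(t)\ge c\,t^{2\chi_0}$ for large $t$. Lemma \ref{lem:H} gives $V(t(\theta))\le C/\theta^2$ for small $\theta$. Therefore $U(x)\le x/\chi_0+C$, that is,
\[
\beta(x)\ge(1/\kappa-1/\chi_0)\,x-C .
\]
The set of $x'\le x$ such that $e^{-x'}$ is a record has measure at least $(\beta(x)-C)/\eta\ge cx-C$. Its image under $U$ has measure at least $2(cx-C)$ and lies in $[U(0),U(x)]$, where $U(x)\le(2+\eta)x$. So $\cT$ has positive lower logarithmic density. Cases (1) and (2) are given by Proposition \ref{prop:lower}.
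\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Assumption \eqref{eq:E} holds with $\eta=0$ and $M=M_0$, so Proposition \ref{prop:slab}(a) gives $\Var(h_t-h_{t-s})\le Cs$. The Poincar\'e inequality in the noise before time $s$ gives $\E\Var(h_t\mid\cG_s)\le R(0)s$. By Proposition \ref{prop:lower}, $V(t)\ge c(\log t)^{2/3}$ for large $t$. Lemma \ref{lem:warm} completes the proof.
\end{proof}

\end{document}
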